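\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{\sc theorem}[section]
\newtheorem{dfn}[thm]{\sc definition}
\newtheorem{pro}[thm]{\sc proposition}
\newtheorem{lem}[thm]{\sc lemma}
\newcommand{\F}{\mathcal F}
\newcommand{\Hom}{\operatorname{Hom}}
\def\Z{{\bf Z}}
\def\Q{{\bf Q}}
\def\R{{\bf R}}
\def\S{{\bf S}}
\def\T{{\bf T}}

\begin{document}

\title[Non-realizable pseudogroups]{Analytic and Riemannian compactly generated pseudogroups which are not realizable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a pseudogroup of real-analytic local transformations of the line which is compactly generated, and is not the holonomy pseudogroup of any foliation of a compact manifold. This answers a question of Meigniez. We also construct dense subgroups of simply connected Lie groups whose pseudogroups are compactly generated, or even compactly presented, and not realizable. The proofs rest on a vanishing theorem for the $\ell^2$-Betti numbers of transversely analytic foliations, and on an obstruction to fibering over a torus.
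\end{abstract}

\maketitle

\section{Introduction}

The transverse dynamics of a foliation is recorded by its holonomy pseudogroup, which is defined up to Haefliger equivalence. A pseudogroup is \emph{realizable} if it arises in this way from a foliation of a compact manifold, of whatever dimension. Haefliger found that realizable pseudogroups are \emph{compactly generated}, and asked about the converse \cite{hae85}\cite{hae02}.

Positive answers are known for several classes of pseudogroups coming from Lie groups \cite{cav97}\cite{hae84}\cite{mei97}. In dimension one, Meigniez has realized all the compactly generated pseudogroups in which the orbits bounding dead end components have commutative isotropy groups \cite{mei16}. He also gave the counterexample \cite{mei10} which is our starting point. It is a smooth pseudogroup on the line, and it depends on a germ which is the identity on exactly one side of a point. Both papers ask whether every \emph{real-analytic} compactly generated pseudogroup of dimension one is realizable.

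We show that the answer is no (theorem \ref{line}). The obstruction is a general property of transversely analytic foliations of codimension one: if a compact leaf meets no closed transversal, then all the $\ell^2$-Betti numbers of its holonomy covering vanish (theorem \ref{acyclic}).

We then show that Haefliger's question has a negative answer for Lie foliations as well (theorem \ref{lie}). These counterexamples are analytic, Riemannian and minimal, and from dimension $12$ on they are compactly presented. To my knowledge, no counterexample with any of these properties was known.

\section{Pseudogroups}

We refer to \cite{hae02} and \cite{mei10} for details. Manifolds, maps and foliations are smooth. The manifolds carrying pseudogroups have no boundary. Pseudogroups of dimension one preserve an orientation, and foliations of codimension one are transversely oriented.

If $G$ is a pseudogroup on $T$ and $U\subset T$ is open, $G|U$ consists of the elements with domain and image in $U$. Two pseudogroups, on $T_0$ and $T_1$, are \emph{equivalent} if they are the restrictions of a pseudogroup on $T_0\sqcup T_1$ each of whose orbits meets both parts. A closed foliated manifold $(M,\F)$ \emph{realizes} $G$ if its holonomy pseudogroup is equivalent to $G$. Orbits then correspond to leaves, and isotropy groups to holonomy groups. Allowing a boundary transverse to $\F$ would not enlarge the class of realizable pseudogroups \cite[\S3]{mei10}. We call $\F$ \emph{transversely analytic} if it realizes a pseudogroup of analytic transformations.

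An element $s\in G$ is \emph{extendable} if it is the restriction of some $\bar s\in G$ to a relatively compact subset of the domain of $\bar s$.

\begin{dfn}\cite{hae85}
$G$ is \emph{compactly generated} if there is a relatively compact open set $T'\subset T$, meeting every orbit, such that $G|T'$ is generated by finitely many elements extendable in $G$.
\end{dfn}

The stronger notion of compact presentation is also due to Haefliger \cite{hae02}. In this paper the term has the following concrete meaning.

\begin{dfn}
$G$ is \emph{compactly presented} if one can choose $T'$, the generators and their extensions as above, together with finitely many words $r_j$ in the generators and open sets $U_j\subset T'$, so that:
\begin{enumerate}
\item $r_j$ is defined on $U_j$, and the same word in the extensions is the identity on a neighbourhood of $\overline{U_j}$;
\item every word which is defined at a point of $T'$, and has trivial germ there, reduces to the empty word by insertions and deletions of words $ss^{-1}$ and $s^{-1}s$ at points of $T'$, and of words $r_j^{\pm1}$ at points of $U_j$.
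\end{enumerate}
\end{dfn}

We shall use the classical developing map.

\begin{lem}\label{dev}
Let a countable group $\Gamma$ act faithfully and analytically on a connected manifold $T$. Let $G$ be a pseudogroup on $T$ all of whose germs are germs of elements of $\Gamma$, and let $(M,\F)$ realize $G$. Then there are a Galois covering $\hat M\to M$ with group $\Gamma$, and an equivariant submersion $D:\hat M\to T$ defining the lifted foliation. If $G$ is the pseudogroup generated by $\Gamma$, then $\hat M$ is connected.
\end{lem}

\begin{proof}
The equivalence provides local submersions $f$ from $M$ to $T$ which define $\F$. Let $\hat M$ be the space of germs of the maps $\gamma\circ f$, with $\gamma\in\Gamma$, and let $D$ be the evaluation map. An element of $\Gamma$ is determined by any one of its germs, so $\Gamma$ acts simply transitively on the fibres of $\hat M\to M$. If $\Gamma$ generates $G$, then $D$ is onto and its fibres are the holonomy coverings of the leaves. Being open with connected fibres and connected image, $D$ has a connected source.
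\end{proof}

\section{The examples}

We begin on the line. Write $\tau(x)=x+1$.

\begin{lem}\label{free}
There are two increasing analytic diffeomorphisms $\alpha$, $\beta$ of $\R$ which commute with $\tau$, fix $0$, and freely generate a free group $F$.
\end{lem}

\begin{proof}
This is the usual Baire argument. Consider the Banach space of bounded holomorphic functions on the strip $|\operatorname{Im}z|<1$ which are $1$-periodic, real on $\R$ and zero at $0$. Let $\mathcal U$ be the open convex subset defined by $u'>-1$ on $\R$. For $u,v\in\mathcal U$ put $\alpha={\rm id}+u$ and $\beta={\rm id}+v$.

Given a nontrivial reduced word $w$, the condition $w(\alpha,\beta)={\rm id}$ defines a closed subset of $\mathcal U^2$. For each $x$, the number $w(\alpha,\beta)(x)$ varies analytically along the segments of $\mathcal U^2$. So if this subset had an interior point, it would be all of $\mathcal U^2$. By trigonometric approximation, the maps ${\rm id}+u$ are uniformly dense in ${\rm Homeo}_+[0,1]$, and $w$ would be a law in that group. This is impossible, since the group contains nonabelian free groups: lift a free subgroup of $PSL(2,\R)$ to $\R\cong(0,1)$. Baire's theorem concludes.
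\end{proof}

Define $\sigma$ on $\R\setminus0$ by $\sigma(x)=x+1$ for $x>0$, and $\sigma(x)=x-1$ for $x<0$.

\begin{thm}\label{line}
For any $\alpha$, $\beta$ as in lemma \ref{free}, the real-analytic pseudogroup $G$ generated on $\R$ by $\alpha$, $\beta$ and $\sigma$ is compactly generated and is not realizable.
\end{thm}

The group $F$ fixes every integer. The germs of $G$ are exactly the germs of the maps $\tau^nw$ ($n\in\Z$, $w\in F$) at the points $x$ such that $x$ and $\tau^nw(x)$ are both negative, both zero or both positive. Thus the two open halflines are invariant, and $\{0\}$ is an orbit. By analyticity, its isotropy group is $F$.

\begin{lem}\label{cg}
$G$ is compactly generated.
\end{lem}

\begin{proof}
The interval $T'=(-2,2)$ meets every orbit and is $F$-invariant. By the above description, $G|T'$ is generated by $\alpha|T'$, $\beta|T'$ and the restriction of $\sigma$ to $\{0<|x|<1\}$. The first two are extendable.

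Since $\alpha$ is analytic, there is $\delta\in(0,1)$ such that $\alpha$ has no fixed point in $\{0<|x|\le\delta\}$. Every point $x$ of this set has an iterate $\alpha^n(x)$, with $n\in\Z$, in $\{\delta<|x|<1\}$. Near $x$ we have $\sigma=\alpha^{-n}\sigma\alpha^n$, and all the intermediate points lie in $T'$. So the third generator can be replaced by the restriction of $\sigma$ to $\{\delta<|x|<1\}$, which is extendable.
\end{proof}

We turn to Lie groups. Fix $q\ge2$, and let $(e_1,\dots,e_q)$ be the standard basis of $\R^q$. Fix real numbers $\lambda_1,\dots,\lambda_q\ge2q$ with $\lambda_1/\lambda_2$ irrational. For $1\le i\le q$, let $F_i\subset SU(2)$ be a free group with basis $a_{i1},\dots,a_{iq}$. Put
\[
\Delta=F_1\times\dots\times F_q\subset K=SU(2)^q,
\]
and define a homomorphism $\chi:\Delta\to\R^q$ by $\chi(a_{ik})=\lambda_ie_k$. We embed $\Delta$ in the simply connected Lie group $K\times\R^q$ by $\gamma\mapsto(\gamma,\chi(\gamma))$.

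Nonabelian free subgroups of $SU(2)$ are dense, so the commutator subgroup of $\Delta$ is dense in $K\times0$. Since $\chi(\Delta)$ is dense in $\R^q$, the group $\Delta$ is dense in $K\times\R^q$.

\begin{thm}\label{lie}
The pseudogroup $G_q$ generated by the left translations of $\Delta$ on $K\times\R^q$ is compactly generated for $q\ge2$, compactly presented for $q\ge3$, and not realizable.
\end{thm}

The finiteness properties are of the kind found in the groups of Stallings and Bieri. We prove them by the Morse theory of Bestvina and Brady \cite{bes97}.

Call $a_{ik}^{\pm1}$ the \emph{letters of colour $i$}. Let $X$ be the cube complex with vertex set $\Delta$ and edges $\{\gamma,s\gamma\}$, where $s$ is a letter, and whose cubes are spanned by letters of distinct colours. It is a product of $q$ trees, hence contractible. For $y\in\R^q$ and $r>0$, let $X(y,r)$ be the full subcomplex on the vertices $\gamma$ such that $|y+\chi(\gamma)|<r$.

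\begin{lem}\label{conn}
There is $r$ such that $X(y,r)$ is $(q-2)$-connected for every $y$.
\end{lem}

\begin{proof}
Let $C=\sum\lambda_i$. For $p\in\R^q$ choose $e(p)\in\{\pm e_1,\dots,\pm e_q\}$ with $\langle p,e(p)\rangle\le-|p|/\sqrt q$. Since $\lambda_i/\sqrt q>1$, there is a positive integer $r$ such that
\begin{equation}\label{down}
|p+v+\lambda_ie(p)|\le|p+v|-1\qquad\text{whenever } |p|\ge r,\ |v|\le C,\ 1\le i\le q.
\end{equation}
Well-order the vertices by the integer part of $|y+\chi(\gamma)|$, breaking ties by an enumeration of $\Delta$. Then $X(y,r)$ is spanned by an initial segment.

Adjoining a later vertex $\gamma$, together with the cubes in which it is the last vertex, amounts to coning off its descending link $Z$. The simplices of $Z$ are the sets of letters which span such a cube at $\gamma$. Let $s_i$ be the letter of colour $i$ with $\chi(s_i)=\lambda_ie(y+\chi(\gamma))$. By (\ref{down}), $s_i\gamma'$ precedes $\gamma'$ for every vertex $\gamma'$ of a cube containing $\gamma$. Hence:
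\begin{quote}
$(*)$ if a simplex of $Z$, possibly empty, has no vertex of colour $i$, then adding $s_i$ to it gives a simplex of $Z$.
\end{quote}
A complex with $n$ colours, distinct on each simplex, and with property $(*)$ is $(n-2)$-connected. For $n=1$ it is nonempty. For $n\ge2$, it is obtained from the star of $s_n$, which is contractible, by coning off the links of the other vertices of colour $n$. These links have property $(*)$ with $n-1$ colours, so the claim follows by induction.

Thus $Z$ is $(q-2)$-connected. By transfinite induction, the pair $(X,X(y,r))$ is $(q-1)$-connected. Since $X$ is contractible, the lemma follows.
\end{proof}

Put $T'=K\times\{|y|<r\}$. Restrict each $a_{ik}$ to $T'\cap a_{ik}^{-1}T'$; these restrictions are extendable. The words in them which are defined at a point $(k,y)\in T'$ are the edge paths of $X(y,r)$ starting at $1$. As $X(y,r)$ is connected, they generate $G_q|T'$. For $q\ge3$ it is simply connected, so the commutators of letters of distinct colours are a sufficient set of relators. These relations hold on all of $K\times\R^q$. This proves the first two assertions of theorem \ref{lie}.

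\section{Dead ends of analytic foliations}

Let $\hat W\to W$ be a Galois covering of a compact manifold, with countable group $\Gamma$; we do not require $\hat W$ to be connected. Write $b_k(\hat W)$ for the von Neumann dimension over $\Gamma$ of the $k$-th reduced homology of the complex of square-summable chains. Call $\hat W$ \emph{$\ell^2$-acyclic} if all these numbers vanish. We use their basic properties: homotopy invariance, invariance under induction from a subgroup, the Euler formula and the Mayer--Vietoris inequality \cite[ch.~1]{luc02}.

\begin{thm}\label{acyclic}
Let $\F$ be a transversely analytic foliation of codimension one on a closed connected manifold $M$.
\begin{enumerate}
\item The universal covering of $M$ is $\ell^2$-acyclic.
\item If a compact leaf $L$ meets no closed transversal, then the holonomy covering of $L$ is $\ell^2$-acyclic.
\end{enumerate}
\end{thm}

Part (1) is a foliated counterpart of L\"uck's theorem on mapping tori \cite{luc94}. Part (2) is akin to Goodman's theorem that, in an orientable $3$-manifold, such a leaf is a torus \cite{goo75}. It plays the role which the finiteness of the homology of the Reeb boundary covering plays in \cite{mei10}.

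The idea is that a transverse flow acts on chains by a strictly triangular matrix. The first lemma is a variant of Linnell's theorem on zero divisors for orderable groups \cite{lin92}, in which the order is allowed to be random.

\begin{lem}\label{triangular}
Let $\Gamma$ act freely on a countable set $\Sigma$, with finitely many orbits. Let $\prec$ be a random strict total order on $\Sigma$ whose law is $\Gamma$-invariant. Let $A$ be a bounded equivariant operator on $\ell^2(\Sigma)$ such that, almost surely, $\langle A\delta_x,\delta_y\rangle\ne0$ implies $x\prec y$. Then $1-A$ is injective.
\end{lem}

\begin{proof}
Put $v_x=(1-A)\delta_x$. Given the order, let $w_x$ be the component of $v_x$ orthogonal to the closed span of $\{v_y:x\prec y\}$. These $v_y$ vanish at $x$, so $\langle w_x,\delta_x\rangle=1$. If $x\prec y$, then $w_y$ lies in that span. Hence the vectors $u_x=w_x/\|w_x\|$ form an orthonormal family in the closure $V$ of the image of $1-A$. They depend measurably on the order.

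The expectation $m(x,y)$ of $|\langle u_y,\delta_x\rangle|^2$ satisfies $m(\gamma x,\gamma y)=m(x,y)$. Let $\Sigma_0$ be a set of orbit representatives, and $\pi$ the orthogonal projection onto $V$. By Bessel's inequality and invariance,
\[
\dim_\Gamma V=\sum_{x\in\Sigma_0}\|\pi\delta_x\|^2
\ge\sum_{x\in\Sigma_0}\sum_{y\in\Sigma}m(x,y)
=\sum_{y\in\Sigma_0}\sum_{x\in\Sigma}m(x,y)=|\Sigma_0|.
\]
This is the dimension of $\ell^2(\Sigma)$. So the kernel of $1-A$ has dimension zero, and is zero.
\end{proof}

Let now $\F$ be any foliation of codimension one on a closed manifold $M$, and $\hat M$ a Galois covering with countable group $\Gamma$. Write $p<p'$ if some positively transverse path in $\hat M$ leads from $p$ to $p'$. This relation is open in $\hat M\times\hat M$ and $\Gamma$-invariant.

\begin{dfn}
The covering $\hat M$ is \emph{orderable} if some dense invariant subset $Y\subset\hat M$ carries a random total preorder, with $\Gamma$-invariant law, in which $p$ is strictly smaller than $p'$ whenever $p<p'$.
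\end{dfn}

For example, if there is an equivariant developing map $D:\hat M\to\R$, one compares the values of $D$, and no randomness is needed.

\begin{pro}\label{push}
If $\hat M$ is orderable, then it is $\ell^2$-acyclic. So is the preimage in $\hat M$ of every compact leaf $L$ which meets no closed transversal.
\end{pro}

\begin{proof}
Let $W\subset M$ be a compact submanifold of codimension $0$ whose boundary, possibly empty, consists of leaves along which the transverse orientation points inwards. We first show that its preimage $\hat W$ is $\ell^2$-acyclic.

Let $\phi$ be the time-one map of a positively transverse flow. It maps $W$ into itself, and is homotopic to the identity in $W$. The lifted flow gives an equivariant map $\hat\phi$ such that $z<\hat\phi(z)$ for all $z$. Lift a Riemannian metric to $\hat M$. By openness and cocompactness, there is $\epsilon>0$ such that, for all $z\in\hat W$,
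\begin{equation}\label{near}
d(p,z)<3\epsilon\ \text{ and }\ d(p',\hat\phi(z))<3\epsilon\quad\Longrightarrow\quad p<p'.
\end{equation}
Triangulate $W$ so that the simplices of $\hat W$ have diameter less than $\epsilon$. Take a simplicial approximation $g$ of $\phi$, defined on a subdivision, and let $\hat g$ be its lift near $\hat\phi$. Subdivision followed by $\hat g$ is an equivariant chain map $A$ of the simplicial complex of $\hat W$, equivariantly chain homotopic to the identity.

For each simplex $x$ of $\hat W$ choose, equivariantly, a point $p_x\in Y$ at distance less than $\epsilon$ from $x$. If a simplex $y$ occurs in $Ax$, there is $z\in x$ with $\hat g(z)\in y$. Since $d(\hat g(z),\hat\phi(z))<\epsilon$, (\ref{near}) gives $p_x<p_y$.

Order the $k$-simplices according to the random preorder on the points $p_x$, breaking ties by independent uniform labels. By lemma \ref{triangular}, $1-A$ is injective on the square-summable $k$-chains. Being null-homotopic, it maps cycles to boundaries. So the space of cycles has no larger dimension than the closure of the space of boundaries, that is, $b_k(\hat W)=0$.

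This applies to $W=M$. After reversing the transverse orientation and the preorder, it also applies when the orientation points outwards along all of $\partial W$.

Given $L$, form its dead end in the classical way. The set $U$ of the endpoints of the positively transverse paths issued from $L$ is open and saturated. It misses $L$, since no closed transversal meets $L$. In a foliation chart with transverse coordinate $t$, it is empty, or everything, or of the form $\{t>c\}$. So $W=\overline U$ is a submanifold as above, and $L$ is a component of $\partial W$. Put $W'=M\setminus U$. Then
\[
b_k(\partial\hat W)\le b_{k+1}(\hat M)+b_k(\hat W)+b_k(\hat W')=0.\qedhere
\]
\end{proof}

\begin{lem}\label{tree}
Let $M$ be connected and $\F$ transversely analytic. Let $N\subset\pi_1M$ be normally generated by a family, possibly empty, of leafwise loops with trivial holonomy. Then the covering $\hat M$ associated with $N$ is orderable, and its leaves have no holonomy.
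\end{lem}

\begin{proof}
We use Haefliger's theorem \cite{hae58}: a transversely oriented Haefliger structure of codimension one on the $2$-disk, with analytic transition maps, cannot be transverse to the boundary.

A closed transversal in $\hat M$ would project to a closed transversal $c$ whose class lies in $N$. There would be a map to $M$ from a disk with holes, equal to $c$ on the outer circle, and to loops of the given family on the inner circles. Near each inner circle the induced structure is defined by a single function, since the holonomy is trivial. Extending these functions over the holes contradicts Haefliger's theorem.

So $\hat M$ has no closed transversal, and a transverse arc meets each leaf at most once. The leaves are therefore closed and without holonomy. The leaf space $\mathcal L$ is a connected oriented $1$-manifold with countable basis, perhaps not Hausdorff. The intersection number with any given leaf vanishes on leafwise loops, and these normally generate $\pi_1\hat M$. So every leaf separates $\hat M$, and $\mathcal L$ is simply connected.

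Recall the structure of such a $1$-manifold \cite{bar98}\cite{rob03}. Two non-separated points share a germ of open half-neighbourhood. Only countably many points, the \emph{branch points}, belong to such pairs. Let $x\ne y$ be points of $\mathcal L$ which are not branch points. Their \emph{spine} consists of $x$, $y$ and the points which disconnect them. It is a disjoint union of closed intervals $I_0,\dots,I_m$, possibly reduced to points, which are crossed in this order on the way from $x$ to $y$. The last point of $I_{j-1}$ and the first point of $I_j$ are non-separated; such a pair is a \emph{cusp}.

We adapt the rise index of Dicks and \v Suni\'c \cite{dic14}. Give the branch points independent uniform labels in $[0,1]$. Count each $I_j$ as $+1$ or $-1$ according as it is crossed positively or negatively. Count each cusp as $+1$ or $-1$ according as the label increases or decreases. Let $r(x,y)$ be the total. It is odd, and $r(y,x)=-r(x,y)$. For three distinct points,
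\begin{equation}\label{rise}
r(x,y)+r(y,z)+r(z,x)=\pm1.
\end{equation}
Indeed, if one of the points lies on the spine of the other two, everything cancels except for the interval containing it, which leaves $\pm1$. Otherwise the three spines form a tripod, whose legs part at a set of points sharing a half-neighbourhood. If one leg arrives through this half-neighbourhood, everything cancels except the cusp between the other two legs. If the legs arrive through three distinct points $a$, $b$, $c$, there remain the cusps $(a,b)$, $(b,c)$, $(c,a)$, whose signs are not all equal.

By (\ref{rise}), the relation $r(x,y)>0$ is transitive. It is thus a random total order on the complement of the branch points, and its law is invariant. If a positive transversal leads from $x$ to $y$, their spine is a single interval and $r(x,y)=1$. Take for $Y$ the union of the leaves which are not branch points.
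\end{proof}

\begin{proof}[Proof of theorem \ref{acyclic}]
For (1), apply lemma \ref{tree} and proposition \ref{push} with $N$ trivial. For (2), let $N$ be normally generated by all the leafwise loops with trivial holonomy. Since the leaves of $\hat M$ have no holonomy, the kernel of $\pi_1L\to\pi_1M/N$ is exactly the kernel of the holonomy of $L$. So the preimage of $L$ is induced from the holonomy covering of $L$, and has the same $\ell^2$-Betti numbers. They vanish by proposition \ref{push}.
\end{proof}

\section{Fibrations over tori}

\begin{thm}\label{torus}
Let $\Lambda$ be a group of cohomological dimension less than $q$, and $F$ a nonabelian free group of finite rank. Let $M$ be a closed connected manifold with an epimorphism $\rho:\pi_1M\to\Lambda\times F$. Then there is no submersion $p:M\to\T^q$ such that $p_*:\pi_1M\to\Z^q$ factors through $\rho$.
\end{thm}

The reason is algebraic, and is in the spirit of Resco's homological bound on the commutative subfields of a division ring \cite{res80}. Put $R=\Q[\Lambda]$ and $S=\Q[\Z^q]=\Q[t_1^{\pm1},\dots,t_q^{\pm1}]$, and let $E$ be the fraction field of $S$. Unmarked tensor products are over $\Q$.

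\begin{lem}\label{koszul}
Let $P$ be a bounded complex of finitely generated free $R\otimes S$-modules. Assume that, over $R$, it is homotopy equivalent to a bounded complex of finitely generated free modules. Then $P_E=P\otimes_SE$ is acyclic.
\end{lem}

\begin{proof}
Let $I$ be an injective $R$-module. Put $B_j=\Hom_R(H_j(P),I)$, on which $S$ acts through $P$. We claim that, as $S$-modules,
\begin{equation}\label{shift}
H^{j+q}\big(\Hom_{R\otimes S}(P,I\otimes S)\big)\cong B_j.
\end{equation}
Let $S$ act on $P\otimes S$ through the second factor. The Koszul complex of the $q$ operators $1\otimes t_i-t_i\otimes1$ on $P\otimes S$ is a resolution of $P$ by free $R\otimes S$-modules. So the left-hand side of (\ref{shift}) is computed by a double complex: the Koszul cochain complex of the corresponding operators on $\Hom_R(P,I\otimes S)$.

Take first the cohomology in the direction of $P$. By the finiteness assumption and the injectivity of $I$,
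\[
H^j\big(\Hom_R(P,I\otimes S)\big)=H^j\big(\Hom_R(P,I)\big)\otimes S=B_j\otimes S.
\]
On $B_j\otimes S$ the operators $1\otimes t_i-t_i\otimes1$ form a regular sequence, with quotient $B_j$. Their Koszul cohomology is therefore $B_j$, concentrated in degree $q$. The spectral sequence degenerates, which proves (\ref{shift}).

Suppose that $P_E$ is not acyclic, and let $h$ be the top degree of its homology. The global dimension of $E[\Lambda]$ is at most the cohomological dimension of $\Lambda$, hence less than $q$. The universal coefficient spectral sequence gives
\[
H^{h+q}\big(\Hom_{E[\Lambda]}(P_E,I\otimes E)\big)=0.
\]
As $P$ is finitely generated and free, (\ref{shift}) identifies this group with $B_h\otimes_SE$. So every element of $B_h$ is killed by a nonzero element of $S$. Choose $I$ containing $H_h(P)$, and apply this to the inclusion. Some nonzero element of $S$ kills $H_h(P)$, whence $H_h(P_E)=0$, a contradiction.
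\end{proof}

\begin{proof}[Proof of theorem \ref{torus}]
Assume that $p_*=\psi\circ\rho$, with $\psi:\Lambda\times F\to\Z^q$. Consider the homomorphism $\pi_1M\to\Lambda\times\Z^q$ which sends $g$ to $(u,\psi(u,v))$, where $\rho(g)=(u,v)$. Let $P$ be the complex of rational simplicial chains of the associated Galois covering. It is a bounded complex of finitely generated free $R\otimes S$-modules.

Over $R$, it is the chain complex of a $\Lambda$-covering of the pullback of $\R^q\to\T^q$ by $p$. Since $p$ is a fibration, this pullback is the product of $\R^q$ with a closed manifold, and has the homotopy type of a finite complex. So lemma \ref{koszul} applies. The complex $P_E$ is acyclic, hence contractible over $E[\Lambda]$.

Tensor $P_E$ over $E[\Lambda]$ with the module $E$ on which $u\in\Lambda$ acts as $t^{-\psi(u,1)}$. The result is acyclic. It computes the homology of $M$ with coefficients in the rank one local system $\mathcal E$ whose monodromy is
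\[
g\longmapsto t^{-\psi(u,1)}\,t^{\psi(u,v)}=t^{\psi(1,v)}.
\]
This monodromy factors through $F$.

Let $B$ be a bouquet of circles with fundamental group $F$. The epimorphism $\pi_1M\to F$ is induced by a map $M\to B$, which has a homotopy section because $F$ is free. So $H_1(B;\mathcal E)$ is a direct summand of $H_1(M;\mathcal E)=0$. But $H_1(B;\mathcal E)\ne0$, since $B$ has negative Euler characteristic.
\end{proof}

\section{Proof of theorems \ref{line} and \ref{lie}}

The finiteness properties have been proved in section 3. It remains to exclude realizations.

\begin{proof}[Proof of theorem \ref{line}]
Suppose that $(M,\F)$ realizes $G$. Then $\F$ is transversely analytic. The orbit $\{0\}$ corresponds to a compact leaf $L$ with holonomy group $F$. The two invariant open halflines correspond to a partition of $M\setminus L$ into two open sets, and a positive transversal can only cross $L$ from the negative one to the positive one. So no closed transversal meets $L$. By theorem \ref{acyclic}, the holonomy covering $\hat L$ is $\ell^2$-acyclic.

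On the other hand, the holonomy epimorphism $\pi_1L\to F$ is induced by a map from $L$ to the bouquet $B$ of two circles, and this map has a homotopy section. So the universal covering $\tilde B$ is an equivariant homotopy retract of $\hat L$. By the Euler formula,
\[
b_1(\hat L)\ge b_1(\tilde B)\ge1,
\]
a contradiction.
\end{proof}

For this particular example, lemma \ref{tree} and the random orders can be bypassed. Lemma \ref{dev}, applied to $\Gamma=F\times\langle\tau\rangle$, gives a covering ordered by its developing map. The preimage of $L$ in it is induced from $\hat L$, and proposition \ref{push} applies directly.

\begin{proof}[Proof of theorem \ref{lie}]
Suppose that $(M,\F)$ realizes $G_q$. Lemma \ref{dev} gives a connected covering $\hat M$ with group $\Delta$, hence an epimorphism $\rho:\pi_1M\to\Delta$, and an equivariant submersion $D:\hat M\to K\times\R^q$. The differential of the second component of $D$ descends to a closed $\R^q$-valued $1$-form $\omega$ on $M$. This form is surjective at every point, and its period homomorphism is $\chi\circ\rho$.

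We follow Tischler \cite{tis70}, using only cohomology classes which come from $\Delta$. Since $\Hom(\Delta,\Q^q)$ is dense in $\Hom(\Delta,\R^q)$, we can add to $\omega$ an arbitrarily small closed form so that the periods become $\chi'\circ\rho$, with $\chi'$ rational. The new form is still surjective at every point. Integrating a suitable integer multiple of it gives a submersion $p:M\to\T^q$ such that $p_*$ factors through $\rho$.

This contradicts theorem \ref{torus}, applied to $F=F_q$ and to $\Lambda=F_1\times\dots\times F_{q-1}$, whose cohomological dimension is $q-1$.
\end{proof}

Apart from density, the group $K$ has only served as a closed connected manifold on which $\Delta$ acts faithfully and analytically. Any other such manifold will do. For $q=2$, the action of $SU(2)^2$ on $\S^3$ gives a minimal Riemannian counterexample on $\S^3\times\R^2$. Embedding $F_1$ and $F_2$ densely in $PSL(2,\R)$ gives a minimal analytic counterexample on $\S^1\times\S^1\times\R^2$.

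\section{Questions}

The results above do not characterize the realizable pseudogroups, even in dimension one. Consider there a compactly generated analytic pseudogroup, and the isotropy groups of the orbits which bound its dead end components. It is sufficient for realizability that these groups be commutative \cite{mei16}. By theorem \ref{acyclic}, it is necessary that their first $\ell^2$-Betti numbers vanish, since this number for a group is at most the one for any connected covering with that group.

{\it Question ---} Is this necessary condition sufficient?
\medbreak

Theorem \ref{lie} shows that compact presentation does not imply realizability in general. Its proof needs several transverse directions, and I do not know what happens with only one.

{\it Question ---} Is every compactly presented pseudogroup of dimension one realizable?
\medbreak

Finally, minimal compactly generated pseudogroups are realizable in dimension one \cite{mei16}, and need not be in dimension four.

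{\it Question ---} Is there a minimal counterexample in dimension two or three?

\end{document}
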